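\documentclass{llncs}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[ruled,vlined]{algorithm2e}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title{Subexponential Algorithms for Finding \\
a Dominating Set of Fixed Size \\
in Degenerate Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Subexponential Algorithms for Finding a Dominating Set}
\institute{}
\maketitle

\begin{abstract}
Alon and Gutner showed that a dominating set of size at most $k$ in a
$d$-degenerate graph with $n$ vertices can be found in $k^{O(dk)}n$ time, and
Jones et al.\ lowered the dependence on the parameters to $3^{dk+o(dk)}$. We
give a deterministic algorithm with running time
$2^{O(d^7k(\log\log k)^4/\sqrt{\log k})}+2^{O(d)}n$. For every fixed $d$ this
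is $2^{o(k)}+O(n)$. We also obtain the bound $2^{o(dk)}n$ whenever
$d=o(\log k)$, and the bound $2^{dk+O(k\log(d+1))}n$ for all $d$ and $k$.

For unrestricted $d$, we prove that the best base of the exponential in $dk$
equals the best base for the general set cover problem, whose value remains
open. Our algorithms use the method behind the recent refutations of the
Exponential Time Hypothesis. The proofs are self-contained and rely on no
complexity assumption.
\end{abstract}

\section{Introduction}

The subject of this paper is the time needed to find a small dominating set in
a sparse graph. A graph is \textit{$d$-degenerate} if its edges can be
oriented, without creating a directed cycle, so that no vertex has more than
$d$ out-neighbors. Graphs of bounded degree have bounded degeneracy, and so do
graphs that exclude a fixed minor or a fixed topological minor. Our main result
is that in every class of bounded degeneracy, a dominating set of size $k$ can
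be found in linear time plus an additive term that is subexponential in $k$.

\textbf{The Dominating Set Problem.} In general graphs the problem is
$W[2]$-complete \cite{DF}. In graphs with a fixed excluded minor it can be
solved in $2^{O(\sqrt k)}n^{O(1)}$ time \cite{DFHT}, by methods that depend on
small separators. Degenerate graphs need not have such separators. Alon and
Gutner \cite{AG} proved that the problem is nevertheless fixed-parameter
tractable for them, with running time $k^{O(dk)}n$. Philip, Raman and Sikdar
\cite{PRS} gave polynomial kernels, also for graphs that exclude a complete
bipartite subgraph. The best previous bound that we know of for $d$-degenerate
graphs is $3^{dk+o(dk)}n^{O(1)}$, due to Jones, Lokshtanov, Ramanujan, Saurabh
and Such\'y \cite{JLRSS}. They also showed that, under the Exponential Time
Hypothesis (ETH), no algorithm runs in $2^{g(d)f(k)}n^{O(1)}$ time with
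$f(k)=o(k)$.

\textbf{Subexponential Algorithms.} In October 2026, OpenAI \cite{OAI} and
Anthropic \cite{Cla} announced refutations of ETH, which remove this obstacle.
Two special cases of our problem have since been solved in subexponential time.
Kundu et al.\ \cite{KPSXZ} treated hitting set with sets of bounded size,
parameterized by the size of the solution. Koana, Kumabe and Nederlof
\cite{KKN} and Chen, Mao and Zhang \cite{CMZ} treated set cover with $N$
elements and sets of bounded size, obtaining time $2^{o(N)}$. The result of
\cite{CMZ} extends to sets of size $o(\log N)$. Set packing, maximum coverage
and edge domination are studied in \cite{Pack}.

Domination in a degenerate graph is a mixture of hitting and covering. A vertex
may be dominated by one of its few out-neighbors, or by one of its possibly
many in-neighbors. Viewed as set cover, the instance has sets of unbounded size
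and a universe much larger than $k$. Viewed as hitting set, it again has sets
of unbounded size. Thus neither result applies directly, and we are not aware
of an earlier subexponential bound for the problem, even for $d=2$.

\textbf{Our Results.} All our algorithms are deterministic. The main one
(Theorem~\ref{main}) finds a dominating set of size at most $k$ in a
$d$-degenerate graph in time
$$
2^{O\left(d^7k(\log\log k)^4/\sqrt{\log k}\right)}+2^{O(d)}n .
$$
The first term is $2^{o(k)}$ for all $d\le(\log k)^{1/15}$. For arbitrary $d$
we get $2^{dk+O(k\log(d+1))}n$ (Theorem~\ref{alld}), which lowers the base in
\cite{JLRSS} from $3$ to $2$ and keeps the time linear in $n$. For
$d=o(\log k)$ we get $2^{o(dk)}n$ (Theorem~\ref{logd}).

The natural goal is an exponent $o(dk)$ with no restriction on $d$. We do not
reach it. We prove instead that the best constant in front of $dk$ is exactly
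the best constant in front of $N$ for set cover with sets of arbitrary size
(Theorem~\ref{equiv}). In particular, any base smaller than $2$ for the whole
range would refute the logarithmic set cover conjecture of Krauthgamer and
Trabelsi \cite{KT}, which is still open \cite{CMZ}.

\textbf{Techniques.} We factor the domination relation through an auxiliary
ground set. The task becomes to choose $k$ small sets whose union meets every
member of a second family of small sets. In this form the two families can be
sparsified one after the other. For the family to be met we use the argument of
Impagliazzo, Paturi and Zane \cite{IPZ}, with the accounting of \cite{CIP}. For
the other we use the canonical covers of \cite{KKN,CMZ}.

The sparse instances are solved algebraically. The summation method in
Lemma~\ref{sum} is that of the ETH refutations, in the form that \cite{CMZ}
describes and attributes to \cite{OAI}. We claim no credit for it, but we
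include a full proof so that nothing here depends on unrefereed work. Its cost
is governed by the degree of the summand. We keep this degree low by sampling
the constraints at geometrically increasing rates, an idea familiar from
probabilistic polynomials \cite{ABFR}, and we derandomize the sampling with the
summation algorithm itself. This step makes the exponent polynomial in $d$.

\section{Preliminaries}

Graphs are simple and undirected, logarithms are to base $2$, and $d,k\ge1$. We
write $\binom{n}{\le x}$ for the number of subsets of size at most $x$ of an
$n$-element set. For real $0<x\le n$ this number is at most $(en/x)^x$. Running
times refer to the word RAM.

An acyclic orientation of a $d$-degenerate graph with outdegrees at most $d$
can be computed in $O(dn)$ time. We fix one, and let $N^+(v)$ be the set of
out-neighbors of $v$. A vertex \textit{dominates} itself and its neighbors. As
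in \cite{AG}, our algorithms accept a \textit{black and white graph}
$G=(B\uplus W,E)$. Here a dominating set may use vertices of both colors, but
only has to dominate $B$. The usual problem is the case $W=\emptyset$.

A set \textit{hits} a family $\cH$ if it meets every member of $\cH$. The
members of such a family are called \textit{edges}. A family \textit{covers} a
set $X$ if its union contains $X$. Given a family of subsets of $U$ with
positive costs, the usual dynamic program over subsets finds a cheapest cover
of every $X\subseteq U$ with $|X|\le x$. It examines each member of the family
once for each such $X$.

We use Hoeffding's inequality in the following form. If $J$ is the number of
heads in at most $Q$ fair coin tosses, then
$\Pr[\,|J-\mathbb{E}J|>\sqrt{\gamma Q}\,]\le2e^{-2\gamma}$.

\section{Sparsification}

\subsection{From Graphs to Set Systems}

The first lemma separates the two ways in which a vertex can be dominated. The
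rule used in its proof to discard edges is from \cite{FK}.

\begin{lemma}\label{kernel}
Let $p=d+2$. Given $k$ and a $d$-degenerate black and white graph $G$ with $n$
vertices, one can compute in $2^{O(d)}n$ time two families $\cF$ and $\cH$,
each consisting of $(pk)^{O(p^2)}$ nonempty sets of size at most $p$, with the
following property. The graph has a dominating set of size at most $k$ if and
only if the union of at most $k$ members of $\cF$ hits $\cH$. Each member of
$\cF$ is marked with a vertex, and the marks of any such members form a
dominating set.
\end{lemma}

\begin{proof}
Introduce a copy $b'$ of each vertex $b$. For every vertex $v$ and every black
vertex $b$ put
$$
F_v=\{v\}\cup\{u':u\in N^+(v)\},\qquad H_b=\{b,b'\}\cup N^+(b).
$$
These sets meet exactly when $v=b$, $v\in N^+(b)$ or $b\in N^+(v)$, that is,
when $v$ dominates $b$. It remains to reduce the number of sets.

Let $s=pk$. Scan the sets $H_b$, and keep $H_b$ unless some $C\subseteq H_b$,
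possibly empty, already lies in $(s+1)^{p-|C|}$ kept sets. No set $C$ ever lies
in more than $(s+1)^{p-|C|}$ kept sets, so the family $\cH$ of kept sets has at
most $(s+1)^p$ members. Suppose that $Z$ hits $\cH$, that $|Z|\le s$, and that
$H_b$ was discarded because of $C$. If $Z\cap C=\emptyset$, then each kept set
containing $C$ contains $C\cup\{z\}$ for some $z\in Z$. There are at most
$s(s+1)^{p-|C|-1}$ such sets, a contradiction. Hence $Z$ meets $H_b$.

Let $\cF$ consist of the distinct nonempty intersections of the sets $F_v$ with
$\bigcup\cH$, each marked with one vertex that produces it. Then
$|\cF|\le(p|\cH|+1)^p$. Radix sorting identifies equal subsets of the sets
$H_b$, so that they share a counter, and it also removes duplicates from $\cF$.
The total time is $2^{O(d)}n$.
\qed
\end{proof}

\subsection{Reducing the Number of Edges}

The next lemma is the sparsification lemma of \cite{IPZ,CIP}, with the size of
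the solution in place of the number of variables. See \cite{KPSXZ} for a
related use.

\begin{lemma}\label{edges}
Let $\cH$ be a family of nonempty sets of size at most $p$, and let $p\ge2$,
$s\ge1$ and $\alpha\ge4p$ be integers. One can list at most
$\alpha^{8p^2s/\alpha}$ families $\cH'$, each with at most $s\alpha^{p-1}$
nonempty edges of size at most $p$, so that a set of size at most $s$ hits
$\cH$ if and only if it hits some $\cH'$. The time is
$\alpha^{8p^2s/\alpha}(|\cH|+s\alpha^p)^{O(1)}$.
\end{lemma}

\begin{proof}
Keep only the inclusion-minimal edges, and put $\tau_i=\alpha^i/(4p)$. For a
nonempty set $C$ and $j>|C|$, call $(C,j)$ \textit{heavy} if $C$ lies in at
least $\tau_{j-|C|}$ edges of size $j$. If there is a heavy pair, choose one
with $j$ minimum and, subject to this, $|C|$ maximum, and branch in two ways.
The first branch inserts $C$. The second inserts $H\setminus C$ for every edge
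$H\supset C$ of size $j$. In both, delete all edges that properly contain an
inserted set. A set hits the family if and only if it hits one of the two
resulting families. No edge ever contains another, and the number of edges does
not grow.

Call an edge \textit{new} if it was inserted by some step. We claim that, for
every nonempty $C'$ and $i>|C'|$, there are always at most $2\tau_{i-|C'|}$ new
edges of size $i$ containing $C'$. This number can grow only in a step that
uses a pair $(C,j)$ with $j>i$. Before that step $(C',i)$ is not heavy, by the
choice of $j$. The first branch adds at most $1\le\tau_{i-|C'|}$ edges. The
second adds edges of size $i$ containing $C'$ only if $i=j-|C|$ and
$C\cap C'=\emptyset$. It then adds fewer than $\tau_{i-|C'|}$, because
$(C\cup C',j)$ is not heavy. This proves the claim.

Give each edge $H$ the weight $\alpha^{-|H|}$. By the claim, the new edges
properly containing $C'$ weigh at most $\alpha^{-|C'|}/2$ in total. This has
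two consequences. First, the new edges deleted in a step weigh at most half as
much as the edges it inserts. Second, the new edges through an element $z$
weigh at most $1/\alpha$, since if $\{z\}$ is an edge then it is the only edge
through $z$. So if the current family has a hitting set of size at most $s$,
the total weight inserted so far is at most $2s/\alpha$. We abandon a branch as
soon as this bound is exceeded.

Every step inserts weight at least $\alpha^{1-p}$, and every step of the second
kind inserts weight at least $1/(4p)$. A surviving path therefore has at most
$2s\alpha^{p-2}$ steps, of which at most $8ps/\alpha$ are of the second kind.
The number of maximal surviving paths is at most
$$
\binom{2s\alpha^{p-2}}{\le8ps/\alpha}\le\alpha^{8p^2s/\alpha}.
$$
When no heavy pair is left, every element lies in at most $\alpha^{p-1}$ edges.
We output the family if it has at most $s\alpha^{p-1}$ edges. Otherwise it has
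no hitting set of size at most $s$.
\qed
\end{proof}

\subsection{Reducing the Number of Sets}

The following lemma is due, in slightly different forms, to \cite{KKN} and
\cite{CMZ}. The proof follows \cite{KKN}.

\begin{lemma}\label{sets}
Let $\cF$ be a family of subsets of $U$ of size at most $p$, let
$1\le\ell\le|U|/p$ be an integer, and put $\beta=2(e|U|/(p\ell))^p$. In time
$\beta^{2\ell}(|\cF|+|U|)^{O(1)}$ one can list at most $\beta^\ell$ subfamilies
of $\cF$, each with at most $2\beta\ell$ members, such that every set covered
by $\cF$ has a minimum cover inside one of them.
\end{lemma}

\begin{proof}
Give the $i$th member of $\cF$ the cost $2^{|\cF|}+2^{i-1}$. Different
subfamilies have different costs, and the cheapest cover of a set is a minimum
cover. Call a subfamily \textit{canonical} if it is the cheapest cover of some
set. Every subfamily $T$ of a canonical family $S$ is the cheapest cover of
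$\bigcup T$, since otherwise replacing $T$ would make $S$ cheaper. Call a
canonical family \textit{small} if it has at most $\ell$ members. A small
family is determined by its union, so there are at most
$\binom{|U|}{\le p\ell}<\beta^\ell$ small families. We compute them all by
dynamic programming.

Consider the following process for a canonical family $S$. Start with
$T=\emptyset$ and $A=\cF$. A \textit{candidate} is a small family $I$ with
$T\subseteq I\subseteq T\cup A$. While $|A|>\beta\ell$, remove from $A$ the
first member that lies in the fewest candidates, and add it to $T$ if it
belongs to $S$. At the end, output $T\cup A$, which contains $S$.

The removed member lies in at most a $1/\beta$ fraction of the candidates, so
each addition to $T$ divides their number by at least $\beta$. If $|T|$ reached
$\ell$, no candidate would remain, although $T$ itself would be one. Thus the
final $T$ is small, and the output has at most $2\beta\ell$ members. The
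process behaves identically on $S$ and on this $T$. It is therefore enough to
run it on every small family.
\qed
\end{proof}

\section{Sums of Low Degree}

A \textit{term} is one of the expressions $x_u$, $1-x_u$ and $1-2x_u$. A
\textit{list of degree $p$} is a finite sequence $\cP$ of polynomials, each
given as a product of between $1$ and $p$ terms. Let $e_m(\cP)$ be the
coefficient of $\xi^m$ in $\prod_{P\in\cP}(1+\xi P)$.

\begin{definition}
Let $\cP_1,\ldots,\cP_c$ be lists of degrees $p_1,\ldots,p_c$ in the variables
$x_1,\ldots,x_N$, and let $I\subseteq\{1,\ldots,N\}$. A basic sum is an
expression
$$
\sum_{x}\ \prod_{i=1}^c e_{m_i}(\cP_i)(x),
$$
where $x$ ranges over the vectors in $\{0,1\}^N$ with a prescribed value of
$\sum_{u\in I}x_u$. Its size is the total number of terms in the lists, and its
degree is $\sum_i m_ip_i$.
\end{definition}

\subsection{Evaluating a Basic Sum}

The idea is to place the variables and the polynomials at the points of a
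high-dimensional cube. Apart from a correction of low rank, the value of a
variable can be delivered to a polynomial by moving along very few coordinates.
Some coordinate is then rarely crossed, and along it the sum nearly factors.

\begin{lemma}\label{sum}
Let $N\le M\le N^2$ and $D\le N^2$, and let $r$ be a power of two with
$2\le r\le N^{1/8}$. Put
$$
\gamma=\left\lceil\log\frac{rM\log N}{N}\right\rceil,\qquad
q=8D\sqrt{\frac{\gamma\log r}{\log N}}.
$$
A basic sum with $N$ variables, size at most $M$, degree at most $D$, and
$c,p_1,\ldots,p_c\le\log^2N$ can be computed in $2^{O(N/r)}\binom{2N}{\le q}$
time.
\end{lemma}

\begin{proof}
We may assume that $N$ is large. Put $Q=\lfloor\log N/(8\log r)\rfloor$ and
$R=\lfloor2\sqrt{\gamma Q}\rfloor$, so that $DR/Q\le q$. Let
$\Omega=(\mathbb{F}_2^{\log r})^Q$ and $K=|\Omega|\le N^{1/8}$. An element
$a\in\Omega$ is called a \textit{label}. It has coordinates $a_1,\ldots,a_Q$,
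each with $r$ possible values. Every term contains one \textit{occurrence} of a
variable.

\textit{Labels.} Fewer than $\sqrt N$ variables have more than $M/\sqrt N$
occurrences. We try all their values and regard them as constants, which costs
a factor $2^{\sqrt N}\le2^{N/r}$. Sort the other variables by decreasing number
of occurrences, and assign the labels to them cyclically. Each label receives
at most $2N/K$ variables, having at most $M/K+M/\sqrt N\le2M/K$ occurrences
altogether.

Next we label the members of the lists, one at a time. For a member $P$, let
the vector $\nu_P\in\mathbb{Z}^\Omega$ count the occurrences in $P$ according
to the label of the variable. Let $n_a$ be the sum of $\nu_P$ over the members
that have received label $a$ so far, and let $\bar n$ be the average of the
$n_a$. Give the next member $P$ a label $a$ with
$\langle n_a-\bar n,\nu_P\rangle\le0$. This increases
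$\sum_a\|n_a-\bar n\|_2^2$ by at most $\|\nu_P\|_2^2\le\sqrt N\|\nu_P\|_1$. In
the end, every entry of every $n_a$ is at most
$$
2M/K^2+(M\sqrt N)^{1/2}\le3M/K^2 .
$$

The \textit{shift} of an occurrence is the sum of the labels of its variable
and its polynomial. By the last bound, the occurrences can be split into at
most $3M/K$ \textit{layers}, so that within a layer all shifts are equal and
the variables have distinct labels. Fix a layer, with shift $w$. For an
assignment $x$, let $X(a)$ be the value of the variable with label $a$ in this
layer, or $0$ if there is none. The occurrence of this layer in a polynomial
with label $a$, if there is one, has the value $X(a+w)$.

\textit{An identity for the shift.} Let $w^{(t)}\in\Omega$ agree with $w$ in
coordinate $t$ and be zero elsewhere. Define operators on the functions
$\Omega\to\mathbb{Q}$ by
$$
(\Pi_tX)(a)=\tfrac12\bigl(X(a)-X(a+w^{(t)})\bigr),\qquad 1\le t\le Q.
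$$
For a character $\chi:\Omega\to\{-1,1\}$, let $J(\chi)$ be the number of $t$
with $\chi(w^{(t)})=-1$. Then $\chi$ is an eigenvector of $\sum_t\Pi_t$ with
eigenvalue $J(\chi)$, and of the translation by $w$ with eigenvalue
$(-1)^{J(\chi)}$. For a random $\chi$, the number $J(\chi)$ counts the heads in
one fair coin toss for each nonzero coordinate of $w$. Call $\chi$ \textit{bad}
if $|J(\chi)-\mathbb{E}J|>\sqrt{\gamma Q}$. At most $2e^{-2\gamma}K$ characters
are bad.

Let $\pi$ be the interpolating polynomial, of degree at most $R$, that
satisfies $\pi(j)=(-1)^j$ for all integers $j$ with
$|j-\mathbb{E}J|\le\sqrt{\gamma Q}$. Write $\hat X(\chi)=\sum_aX(a)\chi(a)$.
Expanding $X$ in characters shows that, when $\theta_1=\cdots=\theta_Q=1$, the
value $X(a+w)$ equals
\begin{equation}\label{deform}
\Bigl(\pi\Bigl(\sum_t\theta_t\Pi_t\Bigr)X\Bigr)(a)
+\frac1K\sum_{\chi\text{ bad}}
\bigl((-1)^{J(\chi)}-\pi(J(\chi))\bigr)\hat X(\chi)\chi(a).
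\end{equation}
Let the vector $\mu(x)$ consist of the numbers $\hat X(\chi)$, for all layers
and their bad characters, followed by $\sum_{u\in I}x_u$. It is linear in $x$.
It has at most $6e^{-2\gamma}M+1\le6N/(r\log N)+1$ entries, each an integer of
absolute value at most $N$. Hence $\mu(x)$ always lies in an explicit set of
size $2^{O(N/r)}$.

\textit{A rarely crossed coordinate.} Regard the $\theta_t$ as indeterminates,
and replace every occurrence by its expression (\ref{deform}). The basic sum
becomes a polynomial $Z(\theta)$ of total degree at most $DR$, and we want
$Z(1,\ldots,1)$. Every monomial of $Z$ has degree at most
$q'=\lfloor DR/Q\rfloor$ in some $\theta_t$. So all the coefficients of $Z$ are
known once we have computed $Z$ modulo $\theta_t^{q'+1}$ for every $t$.

Fix $t$, and write (\ref{deform}) as
$$
L_0(x)+\theta_tL_1(x)+L_2(\mu(x)).
$$
Here $L_0,L_1,L_2$ are linear forms over $\mathbb{Q}[\theta]$, and $L_0$ is the
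first summand of (\ref{deform}) at $\theta_t=0$. The operators $\Pi_{t'}$ with
$t'\ne t$ do not move along coordinate $t$. Therefore $L_0$ involves only
variables whose label agrees with $a$ in that coordinate.

Replace $L_1(x)$ by $L_1(x')$ everywhere, where $x'$ is a new vector of
variables, and let $\Psi(x,x')$ be the resulting summand. Modulo
$\theta_t^{q'+1}$ it has degree at most $q'$ in $x'$. Thus for $x\in\{0,1\}^N$,
M\"obius inversion gives
$$
\Psi(x,x)\equiv
\sum_{\substack{S\subseteq\mathrm{supp}(x)\\|S|\le q'}}\ \sum_{S'\subseteq S}
(-1)^{|S\setminus S'|}\,\Psi(x,\mathbf{1}_{S'})\pmod{\theta_t^{q'+1}}.
$$
There are at most $\binom{2N}{\le q}$ pairs $(S,S')$. For each pair, and each
possible value $\mu^*$ of $\mu(x)$ whose last entry is the prescribed one, it
remains to sum $\Psi(x,\mathbf{1}_{S'})$ over all $x$ with
$S\subseteq\mathrm{supp}(x)$ and $\mu(x)=\mu^*$.

\textit{Factoring the sum.} The summand is the coefficient of
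$\prod_i\xi_i^{m_i}$ in the product $\prod_i\prod_{P\in\cP_i}(1+\xi_iP)$, after
our substitutions. Divide the variables and the factors into $r$ groups
according to coordinate $t$ of their labels. With $S'$ and $\mu^*$ fixed, each
factor depends only on the variables of its own group, and there are at most
$2N/r$ of these. Process the groups in turn, trying all their assignments that
equal $1$ on $S$. For each possible contribution of the processed groups to
$\mu(x)$, store the sum of the products of their factors. The final entry for
$\mu^*$ is the required one. This takes $2^{O(N/r)}$ operations on polynomials
in $\xi$ and $\theta$, in which we drop multiples of $\xi_i^{m_i+1}$.

These polynomials have at most $(D+1)^c(DR+1)^Q=2^{(\log N)^{O(1)}}$ monomials.
The coefficients in (\ref{deform}) have the common denominator $K2^RR!$ and
numerators of $(\log N)^{O(1)}$ bits, so all numbers that arise have $N^{O(1)}$
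bits. These costs are absorbed in $2^{O(N/r)}$.
\qed
\end{proof}

\subsection{Testing for a Hitting Set}

We identify a set $Y\subseteq U$ with its characteristic vector $y$. For a
family $\cB$, let $v_\cB(Y)$ be the number of its edges that $Y$ misses. If
$\cP$ is the list of the polynomials $\prod_{u\in H}(1-y_u)$ with $H\in\cB$,
then
\begin{equation}\label{binom}
e_i(\cP)(y)=\binom{v_\cB(Y)}{i}.
\end{equation}
Thus every polynomial of degree $m$ in $v_\cB$ is a linear combination of
$e_0(\cP),\ldots,e_m(\cP)$. The obvious test for $v_\cH(Y)=0$ has degree
$|\cH|$, which is too large for us. The next lemma gives a much smaller degree.

\begin{lemma}\label{test}
Let $\cH$ consist of at most $g$ nonempty subsets of $U$ of size at most $p$,
where $g\ge1$. Let $h\ge1$ be an integer with $\binom{|U|}{\le s}\le2^h$, and
put $m=64h$ and $L=1+\max\{0,\lceil\log(g/m)\rceil\}$. One can construct
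$\cB_1,\ldots,\cB_L\subseteq\cH$ such that, for all $Y$ with $|Y|\le s$,
$$
\Gamma(Y):=\prod_{i=1}^L\prod_{a=1}^{2m}\Bigl(1-\frac{v_{\cB_i}(Y)}{a}\Bigr)
$$
equals $1$ if $Y$ hits $\cH$ and $0$ otherwise. The construction takes
$(|U|gm)^{O(L)}$ steps. A step may be the evaluation of a basic sum with $|U|$
variables, at most $L+1$ lists of degree $p$, size at most $Lpg$, and degree at
most $2mLp$.
\end{lemma}

\begin{proof}
Let $\cY_j$ be the collection of sets of size at most $s$ that hit
$\cB_1,\ldots,\cB_j$. We ensure that
\begin{itemize}
\item[(i)] $v_{\cB_j}(Y)\le2m$ for all $Y\in\cY_{j-1}$, and
\item[(ii)] $v_\cH(Y)\le g/2^j$ for all $Y\in\cY_j$.
\end{itemize}
Let $\Gamma_j$ be the part of $\Gamma$ with $i\le j$. By (i), $\Gamma_j$ is the
indicator function of $\cY_j$ among the sets of size at most $s$. Indeed, if
$\cB_i$ is the first family that $Y$ does not hit, then
$1\le v_{\cB_i}(Y)\le2m$. Property (ii) is trivial for $j=0$. For $j=L-1$ it
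gives $v_\cH\le m$ on $\cY_{L-1}$, so we can finish with $\cB_L=\cH$.

Let $1\le j<L$ and $\rho=2^{j-1}m/g<1$. Put every edge into $\cB_j$
independently with probability $\rho$, and let
$\Delta(Y)=v_{\cB_j}(Y)-\rho v_\cH(Y)$. For $Y\in\cY_{j-1}$ we have
$\rho v_\cH(Y)\le m$, and hence $\mathbb{E}e^{t\Delta(Y)}\le e^{t^2m}$ for
$|t|\le1$. Apply the inequality $z^{2h}\le(2h/(et))^{2h}(e^{tz}+e^{-tz})$ with
$t=\sqrt{2h/m}$. It gives $\mathbb{E}\Delta(Y)^{2h}\le2(2hm)^h$. Consequently
$$
\Phi=\sum_{|Y|\le s}\Gamma_{j-1}(Y)\,\Delta(Y)^{2h}
$$
has expectation at most $(8hm)^h<(m/2)^{2h}$. If $\Phi$ does not exceed its
expectation, then $|\Delta(Y)|<m/2$ for all $Y\in\cY_{j-1}$. This implies (i).
It also implies (ii), because $v_{\cB_j}(Y)=0$ then forces
$\rho v_\cH(Y)<m/2$.

To find such a $\cB_j$, decide the edges one at a time, without ever increasing
the conditional expectation of $\Phi$. Suppose that $Y$ misses $v_1$ accepted
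edges, $v_2$ rejected edges and $v_3$ undecided edges. The $i$th moment of a
binomial variable with $v_3$ trials is a polynomial of degree at most $i$ in
$v_3$. So the conditional expectation of $\Delta(Y)^{2h}$ is an explicit
polynomial of total degree at most $2h$ in $v_1,v_2,v_3$. By (\ref{binom}), the
conditional expectation of $\Phi$ is a linear combination of at most
$(|U|+1)(2m+1)^{j+2}$ basic sums of the stated kind.
\qed
\end{proof}

\subsection{Testing for a Cover}

For $A\subseteq U$ put $\chi_A(z)=\prod_{u\in A}(1-2z_u)$. Let $\cC$ be a
family of subsets of $U$ of size at most $p$. For $1\le i\le p$, let $\cA_i$ be
the list of all $\chi_A$ such that $|A|=i$ and $A$ is contained in a member of
$\cC$. For $Y\subseteq U$ and nonnegative integers
$\mathbf{m}=(m_1,\ldots,m_p)$ with $\sum_iim_i=|Y|$, define
$$
\Sigma(Y,\mathbf{m})=
\sum_{z\in\{0,1\}^U}\chi_Y(z)\prod_{i=1}^pe_{m_i}(\cA_i)(z).
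$$

\begin{lemma}\label{cover}
The number $\Sigma(Y,\mathbf{m})$ is nonnegative. It is positive for some
$\mathbf{m}$ with $\sum_im_i\le k$ if and only if at most $k$ members of $\cC$
cover $Y$.
\end{lemma}

\begin{proof}
By orthogonality, $2^{-|U|}\Sigma(Y,\mathbf{m})$ counts the ways of choosing
$m_i$ sets from each $\cA_i$ so that their symmetric difference is $Y$. The
sizes of the chosen sets add up to $|Y|$, so this happens exactly when they
partition $Y$. Such a partition into at most $k$ parts exists if and only if at
most $k$ members of $\cC$ cover $Y$.
\qed
\end{proof}

\section{Algorithms for the Dominating Set Problem}

\subsection{Graphs of Small Degeneracy}

We now combine the lemmas into our main result.

\begin{theorem}\label{main}
For all $d\ge1$ and $k\ge4$, one can find a dominating set of size at most $k$
in a $d$-degenerate black and white graph with $n$ vertices, or determine that
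none exists, in time
$$
2^{O\left(d^7k(\log\log k)^4/\sqrt{\log k}\right)}+2^{O(d)}n .
$$
\end{theorem}

\begin{proof}
Put $p=d+2$, $s=pk$, $\lambda=\log k$ and $\Lambda=\log\lambda$. Compute $\cF$
and $\cH$ by Lemma~\ref{kernel}. It suffices to decide whether the union of at
most $k$ members of $\cF$ hits $\cH$. To find such members, go through $\cF$
and delete each member whose deletion leaves the answer positive. What remains
is a solution.

There is a simple way to decide this. Build a set $Y$ by branching, to depth
$s$, on the elements of an edge that $Y$ misses. Whenever $Y$ hits $\cH$,
compute its minimum cover by dynamic programming. This takes
$(2p)^s(pk)^{O(p^2)}=2^{O(p^3k)}$ time, which is within the stated bound if $k$
is bounded or $p>\lambda^{1/8}$. So assume that $k$ is large and
$p\le\lambda^{1/8}$. Then $\cF$ and $\cH$ have $2^{\lambda^{O(1)}}$ members. We
run Algorithm~\ref{alg}, with
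$$
\alpha=\lceil\lambda^2\rceil,\qquad g=s\alpha^{p-1},\qquad
\ell=\lceil k/\lambda^2\rceil,\qquad h=\lceil s\log(epg/s)\rceil .
$$

\begin{algorithm}[t]
\DontPrintSemicolon
\KwIn{Families $\cF$ and $\cH$ of sets of size at most $p$, integer $k$}
\KwOut{$YES$ if the union of at most $k$ members of $\cF$ hits $\cH$, and $NO$
otherwise}
\ForAll{families $\cH'$ listed by Lemma~\ref{edges}}{
$U\leftarrow\bigcup\cH'$, padded with new elements to size $pg$\;
Construct $\Gamma$ for $\cH'$ by Lemma~\ref{test}\;
\ForAll{families $\cC$ listed by Lemma~\ref{sets} for $\{F\cap U:F\in\cF\}$}{
\ForAll{$\mathbf{m}=(m_1,\ldots,m_p)$ with $\sum_im_i\le k$}{
$j\leftarrow\sum_iim_i$\;
\If{$\sum_{Y\subseteq U,\,|Y|=j}\Gamma(Y)\,\Sigma(Y,\mathbf{m})>0$}{
\Return{$YES$}}
}}}
\Return{$NO$}
\caption{$CoverAndHit(\cF,\cH,k)$}\label{alg}
\end{algorithm}

Suppose that the algorithm answers $YES$. By Lemmas~\ref{test} and~\ref{cover},
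some set $Y$ of size $j\le s$ hits $\cH'$ and is covered by at most $k$ members
of $\cF$. By Lemma~\ref{edges}, $Y$ hits $\cH$. Conversely, suppose that the
union $Z$ of at most $k$ members hits $\cH$. As $|Z|\le s$, it hits some
$\cH'$, and so does $Y=Z\cap U$. Some $\cC$ contains a minimum cover of $Y$.
All the summands in the test are nonnegative, so the test succeeds for some
$\mathbf{m}$.

We turn to the running time. Lemma~\ref{edges} lists
$2^{O(p^3k\Lambda/\lambda^2)}\le2^{O(k/\lambda)}$ families, and
$|U|=k\lambda^{O(p)}$. In Lemma~\ref{sets} we have $\beta=\lambda^{O(p^2)}$ and
$\beta^{2\ell}\le2^{O(k/\lambda)}$. Each $\cC$ has at most $k\lambda^{O(p^2)}$
members, and the same bound holds for the total number of terms in the lists
$\cA_i$. In Lemma~\ref{test} we have $s\le m=O(p^2k\Lambda)$ and
$L=O(p\Lambda)$. There are at most $(k+1)^p$ vectors $\mathbf{m}$.

If $|Y|=j$, then $\chi_Y(z)=e_j(\cP)(y,z)$, where $\cP$ is the list of the
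polynomials $y_u(1-2z_u)$ with $u\in U$. Together with (\ref{binom}), this
expresses the tested quantity as a linear combination of $(2m+1)^L$ basic sums
in the variables $y$ and $z$, each of degree at most $2mLp+3s$. Altogether the
algorithm evaluates $2^{O(k/\lambda)}$ basic sums, including those of
Lemma~\ref{test}. Each has $O(p\Lambda)$ lists of degree at most $p$, and
parameters
$$
N\in\{|U|,2|U|\},\qquad M=k\lambda^{O(p^2)},\qquad D=O(p^4k\Lambda^2).
$$
Apply Lemma~\ref{sum}, taking for $r$ the least power of two that is at least
$N\lambda/k$. Then $\log r=O(p\Lambda)$ and $\gamma=O(p^2\Lambda)$. Both are
$o(\lambda)$, and the hypotheses of the lemma hold. We get $N/r\le k/\lambda$
and $q\le q^*$, where
$$
q^*=\Theta\bigl(p^{11/2}k\Lambda^3/\sqrt\lambda\,\bigr)\le N .
$$
Finally,
$$
\log\binom{2N}{\le q^*}\le q^*\log\frac{2eN}{q^*}
=O\bigl(p^{13/2}k\Lambda^4/\sqrt\lambda\,\bigr).
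$$
Since $p\le3d$, the theorem follows.
\qed
\end{proof}

\subsection{Graphs of Larger Degeneracy}

When $d$ is large, a factor $d^{O(k)}$ is negligible next to $2^{dk}$, and for
this price the problem reduces to set cover. The branching below is close to
that of \cite{JLRSS}. The saving comes from the count of its leaves, which uses
the fact that at most $k$ steps on any path select a vertex.

\begin{lemma}\label{branch}
Finding a dominating set of size at most $k$ in a $d$-degenerate black and
white graph with $n$ vertices reduces, in $(d+1)^{O(k)}n$ time, to at most
$(e(d+1)^2)^k$ instances of set cover. Each has at most $dk$ elements and at
most $n$ sets, all of size at most $d$.
\end{lemma}

\begin{proof}
Maintain a set $S$ of selected vertices and a set $T$ of deferred black
vertices, both initially empty. If some black vertex $b\notin T$ is not
dominated by $S$, branch by either selecting a vertex of $\{b\}\cup N^+(b)$ or
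deferring $b$. Allow only branches with $|S|\le k$ and $|T|\le dk$. If there is
no such $b$, output the following instance. The elements are the vertices of
$T$ not dominated by $S$, the sets are the intersections of the sets $N^+(v)$
with these elements, and the budget is $k-|S|$. Any solution of it extends $S$
to a dominating set of size at most $k$.

Conversely, let $S^*$ be a dominating set of size at most $k$. Follow the path
that selects a vertex of $S^*\cap(\{b\}\cup N^+(b))$ when there is one, and
defers $b$ otherwise. Each deferred vertex is an out-neighbor of a vertex of
$S^*$. Hence $|T|\le dk$, and $S^*\setminus S$ solves the resulting instance.

A path has at most $k$ selections, with at most $d+1$ options each, and at most
$dk$ deferrals. The tree thus has at most
$\binom{dk+k}{k}(d+1)^k\le(e(d+1)^2)^k$ leaves. Its depth is at most $dk+k$,
and each node takes $O(dn)$ time.
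\qed
\end{proof}

\begin{theorem}\label{alld}
For all $d$ and $k$, a dominating set of size at most $k$ in a $d$-degenerate
black and white graph with $n$ vertices can be found, if one exists, in
$2^{dk+O(k\log(d+1))}n$ time.
\end{theorem}

\begin{proof}
Solve each instance of Lemma~\ref{branch} by dynamic programming, in
$2^{dk}(dk)^{O(1)}n$ time.
\qed
\end{proof}

For the next theorem we solve these instances in the way that \cite{CMZ} solves
set cover with sets of sublogarithmic size.

\begin{theorem}\label{logd}
For every $a>0$ there is $\varepsilon>0$ such that the problem of
Theorem~\ref{alld} can be solved in $O(2^{adk}n)$ time whenever
$d\le\varepsilon\log k$.
\end{theorem}

\begin{proof}
Choose $d_0$ so that the factors $(d+1)^{O(k)}$ and $(e(d+1)^2)^k$ in
Lemma~\ref{branch} are at most $2^{adk/2}$ for $d\ge d_0$. Theorem~\ref{alld}
handles bounded $k$, and Theorem~\ref{main} handles $d<d_0$. So let $d\ge d_0$,
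and let $k$ be large in terms of $\varepsilon$.

Consider an instance from Lemma~\ref{branch}, and let $Y$ be its set of
elements. Remove duplicate sets by radix sorting, which leaves
$2^{O(\log^2k)}$ sets. As before, it suffices to solve the decision problem.
Embed $Y$ in a set $U$ of size $N=dk$, and apply Lemma~\ref{sets} with $p=d$
and $\ell=\lceil\sqrt\varepsilon k\rceil$. Writing $\eta=\log(1/\varepsilon)$,
we have $\beta=2^{O(d\eta)}$ and
$\beta^{2\ell}=2^{O(N\sqrt\varepsilon\,\eta)}$.

For each listed family we apply Lemma~\ref{cover}. Since $\chi_Y=e_{|Y|}(\cP)$
for the list $\cP=(1-2z_u)_{u\in Y}$, each of the at most $(k+1)^d$ numbers
$\Sigma(Y,\mathbf{m})$ is a basic sum. Its degree is at most $2N$, and its size
is at most $N2^{O(d\eta)}\le N^{1+O(\varepsilon\eta)}$. Use Lemma~\ref{sum},
taking for $r$ the least power of two that is at least $1/\varepsilon$. Then
$\gamma=O(\varepsilon\eta\log N)$ and $q=O(N\sqrt\varepsilon\,\eta)$. The
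instance is therefore solved in $2^{O(N\sqrt\varepsilon\,\eta^2)}$ time, which
is at most $2^{adk/2}$ for small $\varepsilon$.
\qed
\end{proof}

\subsection{The Best Base}

Let $\sigma$ be the infimum of all $a\ge0$ for which set cover, with $N$
elements and $m$ sets of arbitrary size, can be decided in
$2^{aN}(N+m)^{O(1)}$ time. Let $\delta$ be the infimum of all $a\ge0$ for which
a single algorithm decides, for all $d$ and $k$, whether a $d$-degenerate graph
with $n$ vertices has a dominating set of size at most $k$ in $2^{adk}n^{O(1)}$
time. In both defin'ions the algorithms are deterministic, and the hidden
constants may depend on $a$.

\begin{theorem}\label{equiv}
$\delta=\sigma$.
\end{theorem}

\begin{proof}
Let $a>\sigma$ and $\varepsilon>0$. For $d$ at least some $d_0(\varepsilon)$,
Lemma~\ref{branch} gives the running time $2^{(a+\varepsilon)dk}n^{O(1)}$. For
$d<d_0$, Theorem~\ref{main} gives $2^{\varepsilon k}n^{O(1)}$, the case $k<4$
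being trivial. Hence $\delta\le\sigma$.

Now suppose that domination can be decided in $O(2^{adk}n^c)$ time. Fix a large
integer $\kappa$, and consider a set cover instance with $N$ elements. A
solution partitions the elements into nonempty pieces, each contained in a
different chosen set. Fewer than $\kappa^2$ pieces have more than $N/\kappa^2$
elements. Guess their sets, remove the elements that these cover, and decrease
the budget. The other pieces can be packed greedily into $\kappa$ bundles, each
with at most $b=\lfloor N/\kappa+N/\kappa^2\rfloor$ elements. Guess the numbers
$t_1,\ldots,t_\kappa$ of pieces in the bundles, subject to $\sum_it_i$ being
within the budget. There are polynomially many guesses. Compute a minimum cover
of every set of at most $b$ remaining elements.

Build a graph as follows. Start with the remaining elements, two vertices
$u_i,u_i'$ for each $1\le i\le\kappa$, and two adjacent vertices $o,o'$. For
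every $i$, and every set $X$ of at most $b$ remaining elements that can be
covered by at most $t_i$ sets, add a vertex $(i,X)$. Join it to $u_i$, $u_i'$,
$o$ and the elements of $X$. This graph is $(b+3)$-degenerate and has
$O(\kappa\binom{N}{\le b}+N)$ vertices.

A dominating set must meet $\{o,o'\}$ and, for each $i$, the set consisting of
$u_i$, $u_i'$ and the vertices $(i,X)$. If it has at most $\kappa+1$ vertices,
it consists of one vertex from each of these sets. The vertex for index $i$
dominates both $u_i$ and $u_i'$, so it has the form $(i,X_i)$. The sets $X_i$
then cover the remaining elements. Conversely, given such sets, $o$ and the
vertices $(i,X_i)$ form a dominating set. So the set cover instance is solvable
if and only if, for some guess, there is a dominating set of size $\kappa+1$.

We have $(b+3)(\kappa+1)\le(1+1/\kappa)^2N+O(\kappa)$ and
$\log\binom{N}{\le b}=O(N\log\kappa/\kappa)$. Therefore
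$$
\sigma\le a(1+1/\kappa)^2+O\bigl((c+1)\log\kappa/\kappa\bigr).
$$
Letting $\kappa$ grow gives $\sigma\le a$, and so $\sigma\le\delta$.
\qed
\end{proof}

\section{Concluding Remarks}

\begin{itemize}
\item We have not determined $\delta$ beyond $0\le\delta=\sigma\le1$. Our
method stops when $d$ is a large multiple of $\log k$, because the parameter
$\gamma$ in Lemma~\ref{sum} is then no longer small compared with $\log N$. By
Theorem~\ref{equiv}, lowering the base for all $d$ is the same task as lowering
it for set cover.
\item We made no effort to minimize the powers of $d$ and $\log\log k$ in
Theorem~\ref{main}. It would be interesting to know whether the exponent can be
brought down to $O(dk/\sqrt{\log k})$ for slowly growing $d$.
\item The problem is fixed-parameter tractable for the larger class of graphs
with no $K_{t,t}$ subgraph \cite{PRS}. Lemma~\ref{kernel} depends on an
orientation with small outdegrees, which these graphs need not have. Do they
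also admit a $2^{o(k)}n^{O(1)}$ time algorithm?
\end{itemize}

\end{document}
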